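\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{\mathbf k}
\newcommand{\bo}{\boldsymbol\omega}
\newcommand{\bp}{\boldsymbol\phi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\bA}{\mathbb A}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\spn}{span}
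\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Validity of Whitham's equations for 1D NLS]{Validity of Whitham's modulation equations\\ for periodic waves of\\ 1D nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Whitham's equations govern slow modulations of periodic waves with non-constant modulus of one-dimensional nonlinear Schr\"odinger equations. The modulations have size of order one, the approximation holds on their natural time scale, and integrability is not assumed. First, in a family of strongly stable waves, every smooth solution of the modulation equations is followed by true solutions for as long as it stays smooth. Second, in a family of nondegenerate waves, stable or not, every analytic solution is followed on a short interval of slow time. Finally, we show that the first result applies near all snoidal waves and to waves of non-integrable defocusing equations, and that the second applies near all cnoidal and dnoidal waves.
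\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\psi_t+\psi_{xx}+f(|\psi|^2)\psi=0,\qquad x\in\R,
\end{equation}
with $f$ real and analytic on $[0,\infty)$. The cubic case $f(s)=bs$ is completely integrable, but we assume no such structure for $f$. The equation commutes with translations and phase rotations, and its \emph{periodic waves}
\begin{equation}\label{wave}
\psi=e^{i(\kappa x-\mu t)}U(kx-\omega t),\qquad U(\theta+2\pi)=U(\theta),\quad k>0,
\end{equation}
come in four-parameter families. Our interest is in waves whose modulus is not constant. For the cubic equation the real ones are the rescaled Jacobi functions $\cn$, $\dn$ (for $b>0$) and $\sn$ (for $b<0$).

A good deal is known about small perturbations of one such wave. Gustafson, Le Coz and Tsai \cite{GLT} characterized the elliptic functions variationally and studied their stability without using integrability; see also \cite{GH,KLT}. Integrable methods give orbital stability against subharmonic perturbations, for $\sn$ in \cite{BDN,GP} and for spectrally stable focusing waves in \cite{DU}. For the Korteweg--de Vries equation, localized perturbations were recently treated in \cite{BdR}. In the other direction, \cite{GLT} justifies a formal computation of Rowlands \cite{Row}, according to which $\cn$ is linearly unstable to long waves.

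That computation is the linearization of a nonlinear theory due to Whitham \cite{Wh}. Suppose that the parameters $w\in\R^4$ of the wave vary by an amount of order one, on the slow scales $X=\eps x$ and $T=\eps t$. Whitham's theory asserts that they obey a system of conservation laws
\begin{equation}\label{whitham}
\partial_Tw+\partial_X\cF(w)=0,
\end{equation}
obtained by averaging. More precisely, \eqref{nls} should have solutions
\begin{equation}\label{shadow}
\psi(x,t)=e^{i(\Phi_0/\eps+\Phi_1)}\,U_{w}\big(\Theta_0/\eps+\Theta_1\big)+O(\eps)
\qquad\text{for } t=O(1/\eps).
\end{equation}
Here $w$ and the phases are evaluated at $(\eps x,\eps t)$. The gradients of $\Theta_0$ and $\Phi_0$ are the local wave numbers and frequencies, and $\Theta_1,\Phi_1$ are bounded corrections. Formal expansions of this kind go back to Luke \cite{Luke}.

Whether \eqref{shadow} is true has remained open outside special situations. For plane waves, where $|U|$ is constant and \eqref{whitham} reduces to gas dynamics, it is known for analytic data \cite{Ge,DS} and, in the defocusing case, for Sobolev data \cite{Gr,BKZ}. For integrable equations, inverse scattering produces modulated waves from particular classes of data \cite{LL,JLM,KMM}. For general dispersive equations, Whitham's system has been justified at the level of the spectrum \cite{BNR,AR} and, for Korteweg--de Vries, of the linearized flow \cite{Ro}. Nonlinear results are available for dissipative systems \cite{DSSS,JNRZ,MZ}. Lebeau \cite{Le} constructed analytic modulated solutions of a supercritical wave equation. We know of no earlier proof of \eqref{shadow} for waves of non-constant modulus of a non-integrable Schr\"odinger equation, and of none for general smooth modulations of such waves, even in the cubic case.

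We prove \eqref{shadow} in two settings. A wave is called \emph{regular} if zero is an eigenvalue of the co-periodic linearized operator with the least possible multiplicity, namely four. A regular wave is called \emph{strongly stable} if \eqref{whitham} is strictly hyperbolic at it and all its other Bloch eigenvalues are imaginary with definite Krein signature. Precise definitions are in Section~\ref{s:prelim}. Our main result is, in short, the following (see Theorem~\ref{t:smooth}).

\begin{theorem}\label{t:1}
Let $w$ be a smooth solution of \eqref{whitham} on $\R\times[0,T_*]$, with square integrable derivatives, taking values in a compact set of strongly stable waves. For small $\eps$, equation \eqref{nls} has a solution satisfying \eqref{shadow} uniformly for $x\in\R$ and $0\le t\le T_*/\eps$. This remains true if its initial value is perturbed by at most $\eps^4$ in $H^1(\R)$.
\end{theorem}

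Neither the wave, nor the variation of $w$, nor $T_*$ has to be small, and $w$ may connect two different wave trains.

The difficulty is to control the linearization around a modulated wave for a time $1/\eps$. Energy alone cannot do this, since even $\sn$ has a whole band of modes of negative energy. Moreover the two symmetries create Jordan blocks, and a generic $O(\eps)$ perturbation of a Jordan block grows like $e^{c\sqrt\eps\,t}$. Following an idea from the dissipative theory \cite{DSSS,JNRZ} and from \cite{Ro}, we split phase shifts off the perturbation. We define them by a damped filter on a lattice. Their differences and the remainder then solve a closed system without Jordan blocks at zero. We build a symmetrizer for this system from the Krein signatures, and an elementary kernel calculus transfers it to the modulated wave.

Theorem~\ref{t:1} does not cover cnoidal waves. Indeed, by the instability theorem of \cite{GLT} and Lemma~\ref{l:long} below, the system \eqref{whitham} has non-real characteristics at $\cn$. Analytic data are then the natural class, and our second result needs no stability assumption (see Theorem~\ref{t:analytic}).

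\begin{theorem}\label{t:2}
Let $w$ be an analytic solution of \eqref{whitham}, with decaying derivatives, taking values in a compact set of regular waves. There is $T_0>0$ such that, for small $\eps$, equation \eqref{nls} has a solution satisfying \eqref{shadow} uniformly for $x\in\R$ and $|t|\le T_0/\eps$.
\end{theorem}

As in \cite{Ge,Le}, the strategy is to make the residual of an approximate solution so small that it beats the exponential growth of errors. We obtain the required bounds on the whole formal expansion from a single contraction argument.

Our last result verifies the hypotheses (see Theorem~\ref{t:examples}).

\begin{theorem}\label{t:3}
All cnoidal, dnoidal and snoidal waves are regular, and so are all real waves of the defocusing equations $f(s)=-s^\sigma$, $\sigma=1,2,\dots$. All snoidal waves are strongly stable. Every equation \eqref{nls} with $f'(0)<0$ has open families of strongly stable waves.
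\end{theorem}

Integrability is used in one place only, to check strong stability of $\sn$. We stress two limitations. The initial data in Theorems~\ref{t:1} and~\ref{t:2} include correctors to the leading profile, and nothing is claimed after $w$ breaks.

Section~\ref{s:prelim} introduces the waves and the modulation equations. Section~\ref{s:approx} constructs approximate solutions and treats analytic modulations. Smooth modulations are treated in Section~\ref{s:smooth}, and the examples in Section~\ref{s:examples}.

\section{Preliminaries}\label{s:prelim}

In this section we fix notation, derive \eqref{whitham}, and state the hypotheses on the waves.

\subsection{Periodic Waves}
We identify $\C$ with $\R^2$ and write $J$ for the rotation by $\pi/2$, keeping the letter $i$ for complexification. With $N(\psi)=f(|\psi|^2)\psi$, equation \eqref{nls} reads $J\psi_t+\psi_{xx}+N(\psi)=0$. Let $\langle U,V\rangle$ be the mean of $U\cdot V$ over $\T=\R/2\pi\Z$, and put
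\[
R=(R_1,R_2)=(\partial_\theta,J),\qquad \bk=(k,\kappa),\qquad \bo=(\omega,\mu),\qquad D=\bk\cdot R .
\]
The function \eqref{wave} is a solution if and only if
\begin{equation}\label{profile}
F(U,\bk,\bo):=D^2U-J(\bo\cdot R)U+N(U)=0 .
\end{equation}
The operators $R_1,R_2$ commute and are skew, so any product of three of them is skew. Hence, for every $U$,
\begin{equation}\label{orth}
\langle JR_lU,R_jU\rangle=\langle DR_lU,R_jU\rangle=\langle N(U),R_jU\rangle=0,
\end{equation}
and in particular $\langle F,R_jU\rangle=0$. The \emph{actions} of $U$ are $\mathcal M_j(U)=-\frac12\langle JR_jU,U\rangle$. They play the roles of momentum and mass. At a solution of \eqref{profile} we set
\[
\cL=-D^2+J(\bo\cdot R)-N'(U),\qquad \cA=-J\cL .
\]
The operator $\cL$ is self-adjoint, $\cL R_jU=0$, and $V_t=\cA V$ is the linearized equation in the frame of the wave.

\begin{definition}
The wave is \emph{regular} if $R_1U,R_2U$ are linearly independent and if the conditions
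\[
\cL V\in\spn(JR_1U,JR_2U),\qquad \langle V,JR_1U\rangle=\langle V,JR_2U\rangle=0
\]
imply $V\in\spn(R_1U,R_2U)$.
\end{definition}

\begin{lemma}\label{l:family}
A regular wave belongs to an analytic family $(U_w,\bo_w)$ of regular waves, parametrized by $w=(\bk,A)\in\R^4$ with $A=\mathcal M(U_w)$. The generalized kernel of $\cA$ on $L^2(\T)$ has dimension four.
\end{lemma}

\begin{proof}
Let $U_*$ be the given wave. Consider the system
\begin{equation}\label{border}
F(U,\bk,\bo)=\alpha\cdot RU,\qquad \mathcal M(U)=A,\qquad \langle U,R_jU_*\rangle=0\quad (j=1,2)
\end{equation}
for $(U,\bo,\alpha)\in H^{s+2}(\T)\times\R^2\times\R^2$, where $s\ge2$. Its linearization at $U_*$, $\alpha=0$, is Fredholm of index zero. Let $(V,\delta\bo,\delta\alpha)$ be in the kernel. Testing against $R_jU_*$ gives $\delta\alpha=0$. Regularity and the last condition in \eqref{border} then give $V=0$, and so $\delta\bo=0$. Conversely, invertibility of the linearization implies regularity, which is therefore an open condition. The implicit function theorem yields the family, since \eqref{orth} forces $\alpha=0$.

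Denote by $\delta U,\delta\bo$ the derivatives of $U_w,\bo_w$ in the direction $\delta w=(\delta\bk,\delta A)$. Then
\begin{equation}\label{var}
\cA\,\delta U=-(\delta\bo\cdot R)U-2JD(\delta\bk\cdot R)U,\qquad \delta A_j=-\langle\delta U,JR_jU\rangle .
\end{equation}
So $R_jU$ and $\partial_{A_j}U$, $j=1,2$, span a four-dimensional invariant space on which $\cA$ is nilpotent and the form $\langle J\cdot,\cdot\rangle$ is nondegenerate. Its complement for this form is invariant, and $\cA$ is injective there by regularity.
\end{proof}

From now on we fix an analytic family $(U_w,\bo_w)$ of regular waves, defined for $w$ in an open set $\mathcal W\subset\R^4$, and a compact set $\mathcal K\subset\mathcal W$.

\subsection{The Modulation Equations}
Given phases $\bp=(\Theta,\Phi)$ depending on $(X,T)=(\eps x,\eps t)$ and a profile $U(\theta,X,T)$, let
\begin{equation}\label{ansatz}
\psi(x,t)=e^{J\Phi/\eps}\,U(\Theta/\eps,X,T),\qquad \bk=\partial_X\bp,\quad \bo=-\partial_T\bp .
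\end{equation}
Then $J\psi_t+\psi_{xx}+N(\psi)=e^{J\Phi/\eps}\cR(\Theta/\eps,X,T)$, where
\begin{equation}\label{res}
\cR=\eps J\partial_TU-J(\bo\cdot R)U+(\eps\partial_X+D)^2U+N(U).
\end{equation}
The operator $\eps\partial_X+D$ commutes with $R_j$. Together with \eqref{orth}, this gives the exact identity
\begin{equation}\label{noether}
\langle\cR,R_jU\rangle=\eps\big(\partial_T\mathcal M_j(U)+\partial_X\langle\eps\partial_XU+DU,R_jU\rangle\big).
\end{equation}
Its leading order, together with $\partial_T\bk+\partial_X\bo=0$, is Whitham's system \eqref{whitham}, with
\[
w=(\bk,A),\qquad \cF(w)=(\bo_w,B_w),\qquad B_{w,j}=\langle DU_w,R_jU_w\rangle .
\]
We shall need the derivative
\begin{equation}\label{varB}
\delta B_j=2\langle D\,\delta U,R_jU\rangle+\langle(\delta\bk\cdot R)U,R_jU\rangle .
\end{equation}

\subsection{Strong Stability}
For $\xi\in\R/\Z$, let $\cL_\xi$ and $\cA_\xi$ be the Bloch operators on $L^2(\T;\C^2)$ obtained by replacing $\partial_\theta$ by $\partial_\theta+i\xi$. Thus
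\begin{equation}\label{Axi}
\cA_\xi=\cA+i\xi(\omega+2kJD)-\xi^2k^2J .
\end{equation}
We write $(\cdot,\cdot)$ for the Hermitian extension of $\langle\cdot,\cdot\rangle$.

\begin{definition}
A regular wave is \emph{strongly stable} if $\cF'(w)$ has four distinct real eigenvalues and
\[
\cA_\xi V=\lambda V,\quad V\ne0,\quad(\xi,\lambda)\neq(0,0)\quad\Longrightarrow\quad (JV,V)\ne0 .
\]
\end{definition}

This is the analogue of Krein's condition for periodic Hamiltonian systems \cite{YS}. For an eigenfunction we have
\begin{equation}\label{krein}
(\cL_\xi V,V)=\lambda(JV,V).
\end{equation}
So all eigenvalues of a strongly stable wave are imaginary. Those with $(\xi,\lambda)\ne(0,0)$ are semisimple, since $(\cA_\xi-\lambda)V'=V$ would give $(JV,V)=((\cL_\xi-\lambda J)V',V)=0$. On their eigenspaces the Hermitian form $(iJV,V)$ has no null vector, so it is definite.

\section{Approximate Solutions and Analytic Modulations}\label{s:approx}

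We construct approximate solutions to all orders, and then prove Theorem~\ref{t:2}. In this section scalar products are extended bilinearly to complex arguments.

\subsection{The Formal Expansion}
Let $q=(U,\bo,\alpha)$ and $\zeta=(\zeta_1,\dots,\zeta_4)\in H^{s+2}(\T)^3\times\C^2$. Consider
\begin{equation}\label{fast}
\begin{gathered}
F(U,\bk,\bo)+J\zeta_1+2D\zeta_2+\zeta_3+(\zeta_4\cdot R)U=\alpha\cdot RU,\\
\mathcal M(U)=A,\qquad \langle U,R_jU_w\rangle=0 .
\end{gathered}
\end{equation}
By the proof of Lemma~\ref{l:family}, this system defines a bounded holomorphic map $q=\Psi(w,\zeta)$ on a complex neighbourhood of $\mathcal K\times\{0\}$, with $\Psi(w,0)=(U_w,\bo_w,0)$.

Let $w=w_0$ be a solution of \eqref{whitham} with values in $\mathcal K$. Let $q_0=\Psi(w_0,0)$, and let $\bp_0=(\Theta_0,\Phi_0)$ satisfy $\partial_X\bp_0=\bk_0$, $\partial_T\bp_0=-\bo_0$. We seek formal series $w^\eps=\sum\eps^nw_n$ and $q^\eps=\sum\eps^nq_n$ such that
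\begin{equation}\label{system}
\begin{gathered}
q^\eps=\Psi\big(w^\eps,\ \eps\partial_TU^\eps,\ \eps\partial_XU^\eps,\ \eps^2\partial_X^2U^\eps,\ \eps\partial_X\bk^\eps\big),\\
\partial_Tw^\eps+\partial_X\big(\bo^\eps,\ \langle\eps\partial_XU^\eps+(\bk^\eps\cdot R)U^\eps,RU^\eps\rangle\big)=0,\qquad w_n|_{T=0}=0\ \ (n\ge1).
\end{gathered}
\end{equation}
The first line gives $\cR=\alpha^\eps\cdot RU^\eps$. The second line and \eqref{noether} give $\langle\cR,R_jU^\eps\rangle=0$. Hence $\alpha^\eps=0$, and
\begin{equation}\label{formal}
\cR=0\quad\text{as a formal series.}
\end{equation}

For $n\ge1$ put $\bp_n=(\Theta_n,\Phi_n)=-\int_0^T\bo_n\,dT'$. By \eqref{system}, $\partial_X\bp_n=\bk_n$. We denote by $\psi^\eps_n$ the function \eqref{ansatz} built from the sums $\sum_{j\le n}\eps^j\bp_j$ and $\sum_{j\le n}\eps^jU_j$. For fixed $n\geq1$ and bounded coefficients, it is of the form \eqref{shadow}.

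We call $w$ a \emph{smooth modulation} on $[0,T_*]$ if it is a smooth solution of \eqref{whitham} with values in $\mathcal K$ and $\partial_Xw\in C([0,T_*];H^s(\R))$ for every $s$.

\begin{proposition}\label{p:wkb}
Suppose that \eqref{whitham} is strictly hyperbolic on $\mathcal W$, and let $w$ be a smooth modulation. Then \eqref{system} has a unique solution whose coefficients of positive order are smooth in $T\in[0,T_*]$ with values in every $H^s(\R\times\T)$. The truncation at order $n$ has $\cR=O(\eps^{n+1})$ in each of these spaces. Consequently
\begin{equation}\label{resH1}
\sup_{0\le t\le T_*/\eps}\|J\partial_t\psi_n^\eps+\partial_x^2\psi_n^\eps+N(\psi_n^\eps)\|_{H^1(\R)}\le C\eps^{n+1/2}.
\end{equation}
\end{proposition}

\begin{proof}
At order $n\ge1$, the first line of \eqref{system} expresses $q_n-\partial_w\Psi(w,0)w_n$ in terms of lower orders. The second line then becomes
\[
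\partial_Tw_n+\partial_X\big(\cF'(w)w_n\big)=\partial_Xg_n,\qquad w_n|_{T=0}=0,
\]
where $g_n$ depends on lower orders only. Each lower order term contains a coefficient of positive order or a derivative of $(w_0,q_0)$, so it lies in every $H^s$. The linear system is uniformly strictly hyperbolic, hence well posed in $H^s$, and induction applies. The coefficients do not depend on the index $s$ used in \eqref{fast}, so they are smooth in $\theta$. The bound on $\cR$ follows from \eqref{formal} and Taylor's formula in $\eps$. Passing from $X$ to $x$ costs a factor $\eps^{-1/2}$.
\end{proof}

\subsection{Analytic Modulations}
Write $\langle X\rangle=(1+|\Re X|^2)^{1/2}$. We call a solution $w$ of \eqref{whitham} with values in $\mathcal K$ an \emph{analytic modulation} if, for some $r>0$, it extends holomorphically to $\{|\Im X|<r,\ |T|<r\}$ with $\langle X\rangle\nabla_{X,T}w$ bounded. The abstract Cauchy--Kovalevskaya theorem \cite{Ni} provides one for every initial value that is holomorphic in a strip, has $\langle X\rangle\partial_Xw$ bounded there, and maps $\R$ into a compact subset of the interior of $\mathcal K$.

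\begin{theorem}\label{t:analytic}
Let $w$ be an analytic modulation. There exist $T_0,c,C,\eps_0>0$ and, for $0<\eps<\eps_0$, an integer $n=n(\eps)$ with the following property. If
\[
\|\psi(0)-\psi_n^\eps(0)\|_{H^1(\R)}\le e^{-2c/\eps},
\]
then \eqref{nls} has a unique solution $\psi\in\psi_n^\eps+C([-T_0/\eps,T_0/\eps];H^1(\R))$ with this initial value, and
\[
\|\psi(t)-\psi_n^\eps(t)\|_{H^1(\R)}\le Ce^{-c/\eps}.
\]
Moreover \eqref{shadow} holds uniformly for $x\in\R$ and $|t|\le T_0/\eps$.
\end{theorem}

\begin{proof}
Take $s=2$ in \eqref{fast}. Decrease $r\le1$ so that a fixed neighbourhood of the complex values of $(w,0)$ lies in the domain of $\Psi$, and so that the second derivatives of $w$ also decay like $\langle X\rangle^{-1}$.

\emph{Step 1: an algebra of formal series.} For $\Lambda\ge1$ let $d=r-|\Im X|-\Lambda|T|$. For a holomorphic function $z$ on $\{d>0\}$, with values in a Banach space, we use the Nagumo norms \cite{Na}
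\[
|z|_n=\sup_{d>0}\,\langle X\rangle\, d^{\,n}\,\|z(X,T)\| .
\]
Apply Cauchy's formula on discs of radius $d/(n+1)$ in $X$ and $d/(\Lambda(n+1))$ in $T$. Let $\partial_T^{-1}$ denote integration along the segment $[0,T]$. For $n\geq1$ we find
\begin{gather*}
|\partial_Xz|_{n+1}\le2e(n+1)|z|_n,\qquad |\partial_Tz|_{n+1}\le2e\Lambda(n+1)|z|_n,\\
|\partial_T^{-1}z|_n\le\frac{|z|_{n+1}}{\Lambda n}.
\end{gather*}
For $0<\rho\le1/\Lambda$, let $\mathfrak B$ be the Banach space of formal series $z=\sum_{n\ge1}\eps^nz_n$ with finite norm $\|z\|=\sum\rho^n|z_n|_n/n!$. Then
\begin{equation}\label{nagumo}
\|\eps\partial_Xz\|+\|\eps\partial_Tz\|\le4e\Lambda\rho\|z\|,\qquad \|\partial_T^{-1}\partial_Xz\|\le\frac{4e}\Lambda\|z\| .
\end{equation}
The norm is submultiplicative, because $|zz'|_{n+n'}\le|z|_n|z'|_{n'}$ and $n!\,n'!\le(n+n')!$. Suppose that $\mathcal N(X,T;z)$ is holomorphic and bounded for $z$ in a fixed ball, and vanishes at $z=0$. Expanding it in multilinear forms, we see that substitution into $\mathcal N$ is Lipschitz on a ball of $\mathfrak B$. The radius and the Lipschitz constant do not depend on $\Lambda$ and $\rho$.

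\emph{Step 2: convergence in $\mathfrak B$.} Write $w^\eps=w_0+\hat w$ and $q^\eps=q_0+\hat q$. Subtract the equations of order zero from \eqref{system} and apply $\partial_T^{-1}$ to the second line. This gives a fixed point problem $(\hat w,\hat q)\mapsto(\hat w',\hat q')$. On a small fixed ball, differences satisfy
\begin{gather*}
\|\Delta\hat q'\|\le C\|\Delta\hat w\|+C\Lambda\rho\,(\|\Delta\hat w\|+\|\Delta\hat q\|),\\
\|\Delta\hat w'\|\le\frac C\Lambda(\|\Delta\hat w\|+\|\Delta\hat q\|),
\end{gather*}
by \eqref{nagumo}, with $C\geq1$ independent of $\Lambda$ and $\rho$. The image of $0$ has norm $O(\rho)$. Choose $\Lambda=36C^2$, and then $\rho\le1/(6C\Lambda)$ small. The map is a contraction with ratio $\frac12$ for the norm $6C\|\hat w\|+\|\hat q\|$. So \eqref{system} has a solution $z=(\hat w,\hat q)$ with $\|z\|=O(\rho)$. It is real for real $(X,T)$, because the iteration preserves this property.

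\emph{Step 3: truncation.} Let $\tau\in\C$ with $|\tau|\le\tau_n:=\rho r/(4n)$. On $\{d\ge r/4\}$ we have
\begin{equation}\label{trunc}
\langle X\rangle\sum_{j=1}^n|\tau|^j\|z_j(X,T)\|\le\sum_{j=1}^n j!\Big(\frac{4|\tau|}{\rho r}\Big)^j\,\frac{\rho^j|z_j|_j}{j!}\le\|z\|.
\end{equation}
Let $\cR_n(\tau)$ be the expression \eqref{res} for the series truncated at order $n$, with $\tau$ in place of $\eps$. By \eqref{trunc} and Cauchy's formula, $\cR_n(\tau)$ is holomorphic in $\tau$ and bounded in $H^2(\T)$ by $C\langle X\rangle^{-1}$ on $\{d\ge r/2\}$, uniformly in $n$. By \eqref{formal} it vanishes to order $n+1$ at $\tau=0$.

Put $c_1=\rho r/(4e)$ and $n=\lfloor c_1/\eps\rfloor$, so that $\eps\le\tau_n/e$. The Schwarz lemma gives
\[
\|\cR_n(\eps)\|_{H^2(\T)}\le C\langle X\rangle^{-1}e^{-c_1/\eps}.
\]
The same bound holds for $\partial_X\cR_n(\eps)$ on $\{d\geq3r/4\}$. So for $\eps|t|\le r/(4\Lambda)$ the residual of $\psi^\eps_n$ is $O(\eps^{-1/2}e^{-c_1/\eps})$ in $H^1(\R)$.

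For $\tau=\eps$, the numbers $j!(4\eps/\rho r)^j$ in \eqref{trunc} decrease with ratio at most $1/e$ for $j\le n$. Hence the terms of order $j\ge2$ add up to $O(\eps^2)$. It follows that $\psi_n^\eps$ is bounded in $W^{1,\infty}$ and is of the form \eqref{shadow}.

\emph{Step 4: the error.} The map $v\mapsto N(\psi^\eps_n+v)-N(\psi_n^\eps)$ is Lipschitz on bounded sets of $H^1(\R)$, uniformly in $\eps$ and $t$. So the equation for $v=\psi-\psi_n^\eps$ is locally well posed in $H^1$. While $\|v\|_{H^1}\le1$, Duhamel's formula and Gronwall's lemma give
\[
\|v(t)\|_{H^1}\le e^{C_1|t|}\big(\|v(0)\|_{H^1}+C|t|\,\eps^{-1/2}e^{-c_1/\eps}\big).
\]
We conclude by taking $c=c_1/4$ and $T_0=\min(r/(4\Lambda),c/C_1)$.
\end{proof}

\section{Smooth Modulations}\label{s:smooth}

This section proves the following precise form of Theorem~\ref{t:1}.

\begin{theorem}\label{t:smooth}
Suppose that the waves $U_w$, $w\in\mathcal W$, are strongly stable. Let $w$ be a smooth modulation on $[0,T_*]$, and let $n\ge5$. There exist $C,\eps_0>0$ with the following property. If $0<\eps<\eps_0$ and
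\[
\|\psi(0)-\psi_n^\eps(0)\|_{H^1(\R)}\le\eps^4,
\]
then \eqref{nls} has a unique solution $\psi\in\psi_n^\eps+C([0,T_*/\eps];H^1(\R))$ with this initial value, and
\[
\|\psi(t)-\psi^\eps_n(t)\|_{H^1}\le C\big(\eps^{-1}\|\psi(0)-\psi_n^\eps(0)\|_{H^1}+\eps^{n-3/2}\big).
\]
In particular \eqref{shadow} holds uniformly for $x\in\R$ and $0\le t\le T_*/\eps$.
\end{theorem}

The theorem will follow from a linear estimate.

\begin{proposition}\label{p:linear}
Under the same hypotheses and for small $\eps$, solutions of
\begin{equation}\label{lin}
v_t=J\big(v_{xx}+N'(\psi_n^\eps)v\big)+h
\end{equation}
satisfy, for $0\le t\le T_*/\eps$,
\[
\|v(t)\|_{H^1}\le\frac C\eps\Big(\|v(0)\|_{H^1}+\int_0^t\|h\|_{H^1}\,dt'\Big).
\]
\end{proposition}

We first study the problem with $w$ frozen.

\subsection{Separating the Phases}
Fix $w\in\mathcal W$ and let $\cA$ act on $L^2(\R,dy/2\pi;\C^2)$. Its symmetry modes are $e_j=k^{-1/2}R_jU_w$; the reason for the normalization appears in \eqref{change}.

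Choose a real Schwartz function $\chi$ whose transform $\hat\chi(s)=\frac1{2\pi}\int\chi e^{-isy}dy$ equals $1$ for $|s|\le\frac14$, is positive for $|s|\le\frac12$, and vanishes for $|s|\ge\frac34$. For $a\in\ell^2(\Z;\C^2)$ put
\[
\tilde a(y)=\sum_la_l\,\chi(y-2\pi l),\qquad \Gamma a=\tilde a\cdot e=\tilde a_1e_1+\tilde a_2e_2,\qquad(\nabla a)_l=a_{l+1}-a_l .
\]
Then $\tilde a'=\sum_l(\nabla a)_l\,\chi_1(y-2\pi l)$, where $\chi_1$ is the Schwartz function with $\hat\chi_1=is\hat\chi/(e^{2\pi is}-1)$. Since $\cA e_j=0$,
\[
\cA\Gamma a=\sum_j\big(\tilde a_j'(\omega+2kJD)+k^2\tilde a_j''J\big)e_j=:\Sigma\,\nabla a
\]
depends only on $\nabla a$.

To a solution of $V_t=\cA V$ we attach phase shifts $a$ by the damped equation
\begin{equation}\label{filter}
a_t=\Gamma^*(V-\Gamma a).
\end{equation}
The pair $Z=(W,b)=(V-\Gamma a,\nabla a)$ then solves the closed system
\[
Z_t=\bA Z,\qquad \bA=\begin{pmatrix}\cA-\Gamma\Gamma^*&\Sigma\\ \nabla\Gamma^*&0\end{pmatrix}.
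\]
We write $\|Z\|_s$ for the norm of $H^s\times\ell^2$.

All these operators commute with translation by one period, so they decompose into Bloch fibers. On the fiber $\xi$ we have $a,b\in\C^2$ and $\nabla=e^{2\pi i\xi}-1$. By Poisson's formula,
\[
\Gamma a=\Big(\sum_l\hat\chi(\xi+l)e^{il\theta}\Big)\,a\cdot e .
\]
The trigonometric polynomial in brackets is nonzero, so $\Gamma^*\Gamma$ is a positive definite $2\times2$ matrix for every $\xi$. For $|\xi|\le\frac14$ we have $\Gamma a=a\cdot e$. Using the variable $\beta=i\xi b/(e^{2\pi i\xi}-1)$ in place of $b$, the system $Z_t=\bA_\xi Z$ then reads
\begin{equation}\label{low}
W_t=\cA_\xi W-\Gamma\Gamma^*W+(\omega+2kJD+i\xi k^2J)\,\beta\cdot e,\qquad \beta_t=i\xi\,\Gamma^*W .
\end{equation}

The next lemma holds for every regular wave. Its second part contains the known link between Whitham's speeds and the Bloch spectrum \cite{BNR,AR}.

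\begin{lemma}\label{l:long}
\textup{(a)} The spectrum of $\bA_\xi$ is the union, with multiplicities, of those of $\cA_\xi$ and $-\Gamma^*\Gamma$.

\textup{(b)} For small $\xi$, consider the restriction of $\bA_\xi$ to the spectral subspace of its four eigenvalues near $0$. In a basis that is smooth in $(\xi,w)$, it has the form $i\xi M(\xi,w)$, where $M$ is smooth and $M(0,w)=\omega-k\cF'(w)$.
\end{lemma}

\begin{proof}
For $\xi\ne0$, the map $(V,a)\mapsto Z$ is an isomorphism of the fiber. In the variables $(V,a)$ the system is triangular, with diagonal blocks $\cA_\xi$ and $-\Gamma^*\Gamma$.

For $\xi=0$ we have $\beta_t=0$, which contributes two zero eigenvalues. The space $\Ran\Gamma=\spn(e_1,e_2)$ is invariant under $\cA-\Gamma\Gamma^*$, whose restriction to it is similar to $-\Gamma^*\Gamma$. On the quotient by this space, $\cA-\Gamma\Gamma^*$ coincides with $\cA$. This proves (a). By Lemma~\ref{l:family}, zero is an eigenvalue of $\bA_0$ of multiplicity four.

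For $\delta w\in\C^4$ define $Z_{\delta w}$ by
\[
\beta=\delta\bk/k,\qquad W=k^{-1/2}\delta U+c\cdot e,
\]
where $c\in\C^2$ is chosen so that $\Gamma^*W=\omega\beta-\delta\bo$. By \eqref{var} and \eqref{low}, $\bA_0Z_{\delta w}=0$. Consider the coordinates
\[
\mathfrak c(Z)=\big(k\beta,\ -k(W,Je_1),\ -k(W,Je_2)\big)\in\C^4 .
\]
By \eqref{orth} and \eqref{var}, $\mathfrak c(Z_{\delta w})=\delta w$. So the $Z_{\delta w}$ span the generalized kernel, and $\mathfrak c$ is an isomorphism on the spectral subspace for small $\xi$.

Since $\cA^*Je_j=0$, formulas \eqref{orth}, \eqref{Axi} and \eqref{low} give
\[
(W_t,Je_j)=i\xi\big[\omega(W,Je_j)+2k(DW,e_j)+k^2(\beta\cdot e,e_j)+i\xi k^2(W,e_j)\big].
\]
Together with $\beta_t=i\xi\Gamma^*W$, this shows that $\mathfrak c(\bA_\xi Z)/(i\xi)$ is smooth in $\xi$. By \eqref{varB}, its value at $\xi=0$ and $Z=Z_{\delta w}$ is
\[
(\omega\,\delta\bk-k\,\delta\bo,\ \omega\,\delta A-k\,\delta B)=(\omega-k\cF'(w))\,\delta w .\qedhere
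\]
\end{proof}

\subsection{The Symmetrizer}
We call a family of operators on $L^2\times\ell^2$, depending on $w$, \emph{smoothing} if its kernel $\mathbb K(y,y';w)$ has the following properties. It is invariant under $(y,y')\mapsto(y+2\pi,y'+2\pi)$, it is smooth, and all its derivatives decay rapidly in $y-y'$. For sequence components, $y$ or $y'$ ranges over $2\pi\Z$.

Equivalently, the fibers are smooth functions of $(\xi,w)$ with values in the bounded operators from $H^{-s}(\T)\times\C^2$ to $H^s(\T)\times\C^2$, for every $s$. By elliptic regularity, the Riesz projections of $\bA_\xi$ on isolated finite groups of eigenvalues have this property locally in $(\xi,w)$.

Set $\mathbb L=\cL\oplus0$. Then $\bA=(\cA\oplus0)+\mathbb B$, with $\mathbb B$ smoothing.

\begin{lemma}\label{l:sym}
Suppose that the waves are strongly stable. For $w$ near $\mathcal K$ there exist smoothing families $\mathbb K=\mathbb K^*$ and $P$, and a constant $c>0$, such that $S=\mathbb L+\mathbb K$ satisfies
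\[
(SZ,Z)\ge c\|Z\|_1^2,\qquad S\bA+\bA^*S=-P^*P .
\]
\end{lemma}

\begin{proof}
We work on the fibers. A Hermitian form is called \emph{conserved} if it is constant along the solutions of $Z_t=\bA_\xi Z$.

\emph{Step 1: the damped modes.} By Lemma~\ref{l:long}, $\bA_\xi$ has two negative eigenvalues, counted with multiplicity, and the rest of its spectrum is imaginary. Let $P$ be the Riesz projection on the negative eigenvalues. It is defined for all $(\xi,w)$ and is smoothing. So is
\[
S_-=\int_0^\infty(e^{t\bA}P)^*e^{t\bA}P\,dt .
\]
This operator is nonnegative, is positive definite on $\Ran P$, and satisfies $S_-\bA+\bA^*S_-=-P^*P$.

\emph{Step 2: the energy.} For $\xi\neq0$ we can recover $a$ and $V$ from $Z$. The form
\[
\mathcal H(Z)=(\cL_\xi V,V)=(\cL_\xi W,W)+2\Re(J\Sigma b,W)+(J\Sigma b,\Gamma a)
\]
is conserved. For $|\xi|\le\frac14$, the last term equals $k^2\|\beta\cdot e\|^2$ by \eqref{orth} and \eqref{low}. Hence $\mathcal H$ extends smoothly to $\xi=0$, is conserved there as well, and differs from $\mathbb L$ by a smoothing family.

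\emph{Step 3: large eigenvalues.} Fix $(\xi_0,w_0)$, and let $\Pi_\rho$ be the Riesz projection on $\{|\lambda|<\rho\}$. The operator $\bA_{\xi_0}^*$ is a bounded perturbation of a skew-adjoint operator with trace class resolvent. By Keldysh's theorem \cite[Theorem V.10.1]{GK}, the root vectors of such an operator span a dense subspace. Hence $\bigcap_\rho\ker\Pi_\rho=\{0\}$.

By Rellich's theorem, the supremum of $\|Z\|_0/\|Z\|_1$ over $\ker\Pi_\rho$ therefore tends to $0$ as $\rho\to\infty$. Since $\mathcal H(Z)\ge c\|Z\|_1^2-C\|Z\|_0^2$, the form $\mathcal H$ is coercive on $\ker\Pi_\rho$ for large $\rho$. We fix such a $\rho$, with the negative eigenvalues inside the circle $|\lambda|=\rho$ and no eigenvalue on it.

\emph{Step 4: the other eigenvalues.} Let $\lambda_0$ be an imaginary eigenvalue at $(\xi_0,w_0)$ with $|\lambda_0|<\rho$. Let $\Pi$ be its Riesz projection, continued to nearby $(\xi,w)$. We claim that $\Ran\Pi$ carries a conserved positive definite form $\mathfrak q$, smooth in $(\xi,w)$. There are three cases.

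If $\xi_0\ne0$, the map $Z\mapsto V$ has kernel $\Ran P$. At $(\xi_0,w_0)$ it therefore sends $\Ran\Pi$ isomorphically onto the eigenspace of $\cA_{\xi_0}$. By strong stability we can take $\mathfrak q=\pm(iJV,V)$.

If $\xi_0=0$ and $\lambda_0\ne0$, then $b=0$ on $\Ran\Pi$ at $(0,w_0)$. By the proof of Lemma~\ref{l:long}(a), $W$ is equal modulo $\spn(e_1,e_2)$ to an element $V$ of the eigenspace of $\cA$, and $Z\mapsto V$ is bijective. So $\mathcal H(Z)=\lambda_0(JV,V)$ is definite, and we take $\mathfrak q=\pm\mathcal H$.

If $\xi_0=0$ and $\lambda_0=0$, we use Lemma~\ref{l:long}(b). By strict hyperbolicity, the matrix $M(\xi,w)$ has simple eigenvalues near $(0,w_0)$. They are real, since the eigenvalues of $\cA_\xi$ are imaginary. We take for $\mathfrak q$ the squared norm of the coordinates in a smooth eigenbasis of $M$.

\emph{Step 5: gluing.} Near $(\xi_0,w_0)$ the form
\[
S_0(Z)=\mathcal H\big((1-\Pi_\rho)Z\big)+\sum_{\lambda_0}\mathfrak q(\Pi Z)
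\]
is conserved, and it differs from $\mathbb L$ by a smoothing term. The sum $S_0+S_-$ is coercive at $(\xi_0,w_0)$, hence nearby. Cover $\R/\Z\times\mathcal K$ by finitely many such neighbourhoods, and average the forms $S_0$ with a smooth partition of unity in $(\xi,w)$. The average is still conserved, because the weights are scalars on each fiber. Adding $S_-$ gives $S$.
\end{proof}

\subsection{The Modulated Problem}

\begin{proof}[Proof of Proposition~\ref{p:linear}]
By density we may assume that $v$ is smooth, with derivatives in $L^2$.

\emph{Step 1: coordinates.} Let $\Theta,\Phi,U,k,\kappa,\omega,\mu$ now denote the truncated sums that define $\psi_n^\eps$. Since $k$ is bounded below, $y=\Theta(\eps x,\eps t)/\eps$ is a global coordinate at each time. Functions of $(X,T)$ become functions of $(\eps y,\eps t)$, whose derivatives are bounded uniformly in $\eps$. We regard $w$ as such a function. Put
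\begin{equation}\label{change}
v(x,t)=k^{1/2}e^{J\Phi/\eps}\,V(y,t),
\end{equation}
and transform $h$ in the same way. The $H^1$ norms of $v$ and $V$ are uniformly equivalent. Using $k_t=-\omega_x$, we turn \eqref{lin} into $V_t=-J\cL^\eps V+h$, with the symmetric operator
\[
\cL^\eps=-\big(k\partial_y+\tfrac12k_y+J\kappa\big)^2+J\big(\omega\partial_y+\tfrac12\omega_y+J\mu\big)-N'(U).
\]
Here $U$ is evaluated at $\theta=y$. The coefficients of $\cL^\eps$ equal those of $\cL$ at $w(\eps y,\eps t)$ up to $O(\eps)$, and their time derivatives are $O(\eps)$. Both statements hold with all $y$-derivatives.

The expression \eqref{res} is equivariant under the groups $e^{sR_j}$. Differentiating in $s$ and using Proposition~\ref{p:wkb}, we find that $e_j^\eps=k^{-1/2}R_jU$ satisfies
\begin{equation}\label{modes}
r_j:=(\partial_t+J\cL^\eps)e_j^\eps=O(\eps^2)\quad\text{in }W^{1,\infty}.
\end{equation}

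\emph{Step 2: calculus.} For a smoothing family $\mathbb K$, let $\Op(\mathbb K)$ be the operator with kernel $\mathbb K(y,y';w(\eps y,\eps t))$. We write $\mathcal O(\eps)$ for operators with norm at most $C_s\eps$ from $H^{-s}\times\ell^2$ to $H^s\times\ell^2$, for every $s$. Put $\mathbb L^\eps=\cL^\eps\oplus0$. The kernels decay rapidly, and $w$ changes by $O(\eps|y-y'|)$ between $y$ and $y'$. So Schur's test gives
\begin{equation}\label{calculus}
\begin{aligned}
\Op(\mathbb K)\Op(\mathbb K')&=\Op(\mathbb K\mathbb K')+\mathcal O(\eps),&\Op(\mathbb K)^*&=\Op(\mathbb K^*)+\mathcal O(\eps),\\
\mathbb L^\eps\Op(\mathbb K)&=\Op(\mathbb L\mathbb K)+\mathcal O(\eps),&\partial_t\Op(\mathbb K)&=\mathcal O(\eps).
\end{aligned}
\end{equation}
The same rule holds for products with $\mathbb L^\eps$ on the right.

\emph{Step 3: the phases.} Let $\Gamma^\eps a=\tilde a\cdot e^\eps$. Define $a$ by \eqref{filter}, with $\Gamma^\eps$ in place of $\Gamma$ and with $a(0)=0$. Let $Z=(W,b)=(V-\Gamma^\eps a,\nabla a)$. Then $a_t=\Gamma^{\eps*}W$, and by \eqref{modes}
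\[
W_t=-J\cL^\eps W-\Gamma^\eps\Gamma^{\eps*}W-\sum_j[J\cL^\eps,\tilde a_j]\,e_j^\eps+h-\tilde a\cdot r .
\]
The commutator involves only $\tilde a'$ and $\tilde a''$, hence only $b$. Therefore
\begin{equation}\label{Zeq}
Z_t=(-J\cL^\eps W,0)+\Op(\mathbb B)Z+\mathcal O(\eps)Z+g,\qquad \|g\|_1\le\|h\|_{H^1}+C\eps^2\|a\|_{\ell^2}.
\end{equation}

\emph{Step 4: the energy estimate.} With $\mathbb K$ from Lemma~\ref{l:sym}, set
\[
Q(Z)=(\cL^\eps W,W)+\Re(\Op(\mathbb K)Z,Z).
\]
Choose cutoffs $\varphi_l$ at scale $\eps^{-1/2}$ with $\sum\varphi_l^2=1$. Their commutators with $\partial_y$ and with $\Op(\mathbb K)$ are $O(\eps^{1/2})$, and $w$ varies by $O(\eps^{1/2})$ on the support of each. Freezing $w$ at a value $w_l$ on each support, we get
\[
Q(Z)=\sum_l(S_{w_l}\varphi_lZ,\varphi_lZ)+O(\eps^{1/2})\|Z\|_1^2 .
\]
So $Q(Z)$ is comparable to $\|Z\|_1^2$ for small $\eps$.

Now differentiate $Q$ along \eqref{Zeq}. The term $\Re(\cL^\eps W,J\cL^\eps W)$ vanishes, and $((\partial_t\cL^\eps)W,W)=O(\eps)\|W\|_{H^1}^2$. Every other term not involving $g$ contains a smoothing factor, so \eqref{calculus} applies to it. We obtain
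\[
\frac{dQ}{dt}=\Re\big(\Op(S\bA+\bA^*S)Z,Z\big)+O\big(\eps\|Z\|_1^2+\|Z\|_1\|g\|_1\big).
\]
By Lemma~\ref{l:sym} and \eqref{calculus}, the first term on the right is $-\|\Op(P)Z\|_0^2+O(\eps)\|Z\|_0^2$. Also $\|a_t\|_{\ell^2}\le C\|Z\|_0$. Hence $\mathcal Y=Q^{1/2}+\eps\|a\|_{\ell^2}$ satisfies
\[
\frac{d\mathcal Y}{dt}\le C\eps\,\mathcal Y+C\|h\|_{H^1},\qquad \mathcal Y(0)\le C\|v(0)\|_{H^1}.
\]
Since $\eps t\le T_*$ and $\|V\|_{H^1}\le C\mathcal Y/\eps$, Gronwall's lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:smooth}]
As in Theorem~\ref{t:analytic}, the equation for $v=\psi-\psi_n^\eps$ is locally well posed in $H^1$, and the solution continues as long as its norm is bounded. It has the form \eqref{lin}. By \eqref{resH1}, $\|h\|_{H^1}\le C(\|v\|_{H^1}^2+\eps^{n+1/2})$ while $\|v\|_{H^1}\le1$. Let $\bar v(t)=\sup_{[0,t]}\|v\|_{H^1}$. Proposition~\ref{p:linear} gives
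\[
\bar v(t)\le C\big(\eps^{-1}\|v(0)\|_{H^1}+\eps^{n-3/2}+\eps^{-2}\bar v(t)^2\big).
\]
The first two terms are $O(\eps^3)$. By continuity, the last one can be absorbed in the left-hand side up to $t=T_*/\eps$.
\end{proof}

\section{Cnoidal, Dnoidal and Snoidal Waves}\label{s:examples}

It remains to verify the hypotheses. We write $m\in(0,1)$ for the elliptic modulus, and $K=K(m)$, $E=E(m)$ for the complete elliptic integrals.

\begin{theorem}\label{t:examples}
\textup{(i)} For the cubic equation, the waves $\cn$, $\dn$ and $\sn$ are regular for every $m$.

\textup{(ii)} If $f$ is a non-constant polynomial with nonpositive coefficients, every non-constant real periodic wave is regular.

\textup{(iii)} The wave $\sn$ is strongly stable for every $m$, and so are all nearby periodic waves.

\textup{(iv)} Suppose that $f'(0)\ne0$. Fix a cnoidal, dnoidal or snoidal wave $u$ of the cubic equation with $b=f'(0)$. For all small $\eta>0$, equation \eqref{nls} has an open family of regular waves close to $\eta u(\eta x)$. If $f'(0)<0$, they are strongly stable.
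\end{theorem}

\begin{remark}
Part (iv) makes Theorem~\ref{t:smooth} applicable, for instance, to the cubic-quintic equations $f(s)=-s\pm s^2$ and to the saturable equation $f(s)=-s/(1+s)$.
\end{remark}

\subsection{Regularity of Real Waves}
Let $u$ be a non-constant real periodic solution of $u''+\mu u+f(u^2)u=0$. Let $\ell$ be the minimal period of $|u|$, so that $u(x+\ell)=\pm u(x)$. This is a wave \eqref{wave} with $k=2\pi/\ell$, $\omega=0$, and $\kappa=0$ or $\pi/\ell$ according to the sign. In the variable $x$, the operator $\cL$ becomes $\operatorname{diag}(L_+,L_-)$, where
\[
L_-=-\partial_x^2-\mu-f(u^2),\qquad L_+=L_--2f'(u^2)u^2 .
\]
It acts on functions with the same periodicity or anti-periodicity as $u$. The wave is regular as soon as $\ker L_+=\spn u'$, $\ker L_-=\spn u$, and the numbers
\[
I_+=\int_0^\ell u\,L_+^{-1}u\,dx,\qquad I_-=\int_0^\ell u'L_-^{-1}u'\,dx
\]
are nonzero.

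\begin{proof}[Proof of Theorem~\ref{t:examples}\textup{(i)--(ii)}]
We begin with $L_-$. Let $\tilde u$ solve $L_-\tilde u=0$ with $u\tilde u'-u'\tilde u=1$. Then $\tilde u(x+\ell)=\pm(\tilde u+\Delta u)(x)$ for some constant $\Delta$. If $\Delta\neq0$, then $\ker L_-=\spn u$. In that case $g=\frac12(\ell\tilde u/\Delta-xu)$ has the right periodicity and $L_-g=u'$. Therefore
\[
I_-=\frac12\int_0^\ell(gu'-g'u)\,dx=\frac14\Big(\int_0^\ell u^2dx-\frac{\ell^2}\Delta\Big).
\]
If $u>0$, then $\Delta=\int_0^\ell u^{-2}$, and $I_->0$ by the Cauchy--Schwarz inequality.

If $u$ changes sign, let $G$ be the primitive of $f$ with $G(0)=0$, and let $\varrho(s)=G(s)/s-f(s)$. The first integral $H=u'^2+\mu u^2+G(u^2)$ is positive. One checks that $\tilde u=H^{-1}\big(u\int_0^x\varrho(u^2)-u'\big)$ has Wronskian $1$ with $u$. Hence
\[
\Delta=H^{-1}\int_0^\ell\varrho(u^2)\,dx .
\]
For $\cn$ we have $\varrho(s)<0$ for $s>0$, so $I_->0$. In case (ii), which includes $\sn$, the wave always changes sign, and $\varrho$ is positive and increasing on $(0,\infty)$. Let $s_*=\max u^2$. Then $\mu+f(s_*)>0$, and so
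\[
0<\frac\Delta{\ell^2}\int_0^\ell u^2dx<\frac{s_*\varrho(s_*)}H=\frac{G(s_*)-s_*f(s_*)}{G(s_*)+\mu s_*}<1 .
\]
Thus $I_-<0$.

We turn to $L_+$. In case (ii), take $u$ odd. Among anti-periodic functions, $u$ is the odd ground state of $L_-$, and $u'$ is the even ground state of $L_+$. Since $L_+>L_-$, the operator $L_+$ is positive on odd functions. So $L_+\ge0$, $\ker L_+=\spn u'$, and $I_+>0$.

For $\cn$ and $\dn$, the kernel of $L_+$ is $\spn u'$ by \cite[Section 4.1]{GLT}. By \cite[Section 3]{GLT}, the mass of the rescaled waves of fixed period is proportional to $K(E-(1-m^2)K)$ and to $KE$ respectively, and has positive derivative in $m$. Along these branches $L_+\partial_mu=(\partial_m\mu)u$. Hence $(\partial_m\mu)I_+=\int_0^\ell u\,\partial_mu\,dx\ne0$.
\end{proof}

\subsection{Strong Stability of $\sn$}
We combine a count of negative directions, as in \cite[Section 4]{GLT}, with the squared eigenfunctions of the Lax pair, as in \cite{BDN}. The additional point is that modes of opposite energy never collide.

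\begin{lemma}\label{l:sn}
The wave $\sn$ is strongly stable for every $m\in(0,1)$.
\end{lemma}

\begin{proof}
By scaling, take $f(s)=-2s$ and $u=m\sn(x,m)$. Then $\mu=1+m^2$, $\ell=2K$ and $u'^2+\mu u^2-u^4=m^2$. The exponent $\xi$ corresponds to functions with multiplier $-e^{2\pi i\xi}$ over the length $\ell$. We call $(\cL_\xi V,V)$ the energy of $V$. By \eqref{krein}, it suffices to show that eigenfunctions with $(\xi,\lambda)\ne(0,0)$ have nonzero energy, and that the Whitham speeds are real and distinct.

\emph{Step 1: negative directions.} By \cite[Section 4.1]{GLT}, $u'$ is the first anti-periodic eigenfunction of $L_+$, and $u$ is the second one of $L_-$. Both eigenvalues are simple. By Floquet theory, for $\xi\ne0$ the operator $\cL_\xi$ is therefore invertible and has exactly two negative eigenvalues.

For $\xi=0$ we have $L_+\ge0$, while $L_-$ has one negative eigenvalue and $I_-<0$. So $\cL$ is nonnegative on the orthogonal complement of $J\ker\cL$, and vanishes there only on $\ker\cL$. Eigenfunctions with $\lambda\ne0$ lie in this complement, so they have positive energy.

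\emph{Step 2: explicit solutions.} For $z\in\R$ put $\varpi=\frac12(z^2+2u^2-\mu)$ and
\[
\mathsf U=\begin{pmatrix}-iz/2&u\\u&iz/2\end{pmatrix},\qquad
\mathsf V=\begin{pmatrix}-i\varpi&zu+iu'\\zu-iu'&i\varpi\end{pmatrix}.
\]
Then $\mathsf V'=[\mathsf U,\mathsf V]$ and $4\det\mathsf V=\nu^2:=(z^2-\mu)^2-4m^2$. Suppose that $|z|<1-m$ or $z>1+m$, and take $\nu>0$. Up to a factor, there is a unique nonzero $\varphi$ with
\[
\varphi'=\mathsf U\varphi,\qquad \mathsf V\varphi=-\tfrac{i\nu}2\varphi .
\]
Direct differentiation shows that
\[
V_z=\big(\varphi_1^2+\varphi_2^2,\ -i(\varphi_1^2-\varphi_2^2)\big)\quad\text{solves}\quad\cA V_z=-i\nu V_z .
\]
The quantity $c=|\varphi_1|^2-|\varphi_2|^2$ does not depend on $x$, and the equation $\mathsf V\varphi=-i\nu\varphi/2$ gives $2c\varpi=\nu|\varphi|^2$. Evaluating at $x=0$, we see that $c$ has the sign of $z^2-\mu$. The energy of $V_z$ is a positive multiple of $\nu\int(|\varphi_1|^4-|\varphi_2|^4)=\nu c\int|\varphi|^2$. So it is negative for $|z|<1-m$.

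Let $\sigma_3=\operatorname{diag}(1,-1)$. By uniqueness, $\sigma_3\varphi(x+\ell)=e^{ip}\varphi(x)$, and $p$ is real because $c\ne0$. Thus $V_z$ has multiplier $e^{2ip}$. Integrating the identity $(\varphi^*\sigma_3\partial_z\varphi)'=-\frac i2|\varphi|^2$ over $[0,\ell]$ gives
\begin{equation}\label{dp}
2\frac{dp}{dz}=-\ell\,\frac{z^2-\gamma}\nu,\qquad \gamma=\mu-\frac2\ell\int_0^\ell u^2dx=\frac{2E}K-(1-m^2).
\end{equation}
Since $E>(1-m^2)K$, we have
\begin{equation}\label{gamma}
1-m^2<\gamma<\mu .
\end{equation}
As $z\to1\pm m$, we have $\nu\to0$, and $V_z$ tends, after normalization, to a Floquet solution of $\cL V=0$. So the multiplier tends to $-1$. At $z=0$ the monodromy of $\mathsf U$ over $2\ell$ is the identity, because $\int_0^{2\ell}u=0$. So the multiplier is $1$ there.

\emph{Step 3: separation of the branches.} Let $\nu_*=1-m^2$. For $0\le\nu\le\nu_*$ define $z_\pm\ge0$ by $z_\pm^2=\mu\pm\sqrt{\nu^2+4m^2}$. By \eqref{dp}, the solution $V_{z_+}$ and its reflection in $x$ have multipliers $-e^{i\vartheta_+}$ and $-e^{-i\vartheta_+}$, in some order. The same holds for $V_{z_-}$ with $\vartheta_-$. Here
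\[
\vartheta_\pm(0)=0,\qquad \vartheta_\pm'(\nu)=\frac{\ell\,|z_\pm^2-\gamma|}{2z_\pm\sqrt{\nu^2+4m^2}} .
\]
By \eqref{gamma}, $z_-^2<\gamma<z_+^2$ and $z_-z_+=\sqrt{\nu_*^2-\nu^2}<\gamma$. Hence, for $0\le\nu<\nu_*$,
\begin{equation}\label{sep}
\vartheta_+'>0,\qquad \vartheta_-'-\vartheta_+'=\frac{\ell(z_-+z_+)}{2\sqrt{\nu^2+4m^2}}\Big(\frac\gamma{z_-z_+}-1\Big)>0 .
\end{equation}
Complex conjugation gives the corresponding solutions for the eigenvalue $+i\nu$.

Eigenfunctions of $\cA_\xi$ for distinct imaginary eigenvalues are $\cL_\xi$-orthogonal. By Step 2, $\vartheta_-(\nu_*)$ is an odd multiple of $\pi$. If it exceeded $\pi$, some $\xi\neq0$ would carry four orthogonal eigenfunctions of negative energy, contrary to Step 1. So
\[
0<\vartheta_+(\nu)<\vartheta_-(\nu)\le\pi=\vartheta_-(\nu_*)\qquad\text{for }0<\nu\le\nu_* .
\]

\emph{Step 4: conclusion.} Let $0<|\xi|\le\frac12$, and define $\nu$ by $\vartheta_-(\nu)=2\pi|\xi|$. Then $\pm i\nu$ are eigenvalues of $\cA_\xi$, with eigenfunctions of negative energy.

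These eigenvalues are geometrically simple. Indeed, the ordinary differential equation $\cA V=-i\nu V$ has a four-dimensional space of solutions. If $\nu<\nu_*$, we have found four solutions with distinct multipliers. If $\nu=\nu_*$, we have two solutions with distinct multipliers different from $1$, the periodic solution $V_0$, and $\partial_zV_z|_{z=0}$. The last one is a solution because $d\nu/dz=0$ at $z=0$, and it grows linearly in $x$ by \eqref{dp}.

An eigenfunction for any other eigenvalue is $\cL_\xi$-orthogonal to the two negative ones. By Step 1 it has positive energy.

Finally, as $\xi\to0$, the four small eigenvalues of $\cA_\xi$ are asymptotic to $\pm2\pi i\xi/\vartheta_+'(0)$ and $\pm2\pi i\xi/\vartheta_-'(0)$. By \eqref{sep} and Lemma~\ref{l:long}, the eigenvalues of $\cF'(w)$ are real and distinct.
\end{proof}

\subsection{Nearby Waves and Other Nonlinearities}

\begin{proof}[Proof of Theorem~\ref{t:examples}\textup{(iii)--(iv)}]
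The substitution $\psi=\eta e^{if(0)t}\tilde\psi(\eta x,\eta^2t)$ replaces $f$ by
\[
f_\eta(s)=\eta^{-2}\big(f(\eta^2s)-f(0)\big),
\]
and it preserves regularity and strong stability. The function $f_\eta(s)$ is analytic in $(\eta,s)$, and $f_0(s)=f'(0)s$. We add $\eta$ as a parameter in Lemmas~\ref{l:family} and~\ref{l:long}. Regular waves then persist for small $\eta$, and so does strict hyperbolicity. By Lemma~\ref{l:sn}, it remains to show that the condition on eigenfunctions is open in $(w,\eta)$.

Suppose not. Then there are parameters converging to those of a strongly stable wave, and normalized eigenfunctions $V_j$ with $(JV_j,V_j)=0$ and $(\xi_j,\lambda_j)\neq(0,0)$. By \eqref{krein} these have zero energy, so they are bounded in $H^1(\T)$. Hence $\lambda_j=(\cL_{\xi_j}V_j,JV_j)$ is bounded too. A subsequence converges in $L^2$ to an eigenfunction of the limiting wave with $(JV,V)=0$. So $(\xi_j,\lambda_j)\to(0,0)$ along it.

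By Lemma~\ref{l:long}, for large $j$ we have $\xi_j\ne0$, and the four small eigenvalues of $\cA_{\xi_j}$, divided by $i\xi_j$, are close to four distinct real numbers. In particular they are simple. Since $\cA_\xi^*=-J\cA_\xi J^{-1}$, the spectrum is invariant under $\lambda\mapsto-\bar\lambda$, so they are imaginary. Then $JV_j$ is the adjoint eigenfunction of the simple eigenvalue $\lambda_j$. This forces $(JV_j,V_j)\ne0$, a contradiction.
\end{proof}

\end{document}
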